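\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\numberwithin{equation}{section}

\newcommand{\pa}{\partial}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbb}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{Global Finite Energy Solutions of Kirchhoff Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the classical Kirchhoff equation
$$\pa_{tt}u-\Big(1+\int_\Omega|\nabla u|^2dx\Big)\Delta u=0,\qquad u|_{\pa\Omega}=0,$$
on an arbitrary bounded domain of any dimension. Let $s>1$. We prove that every initial datum in $H^s\times H^{s-1}$ outside an explicit proper linear subspace, whatever its size, has a global solution which is continuous with values in the energy space. In fact it has a continuum of them, and they do not conserve the energy. Thus uniqueness fails in the energy space, even for smooth data. The exceptional subspace is null for Gaussian measures with power law variances. In the proof we add an external term to the tension, and then replace it step by step with the amplitudes of high modes of the solution itself.
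\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}
Let $\Omega\subset\mb{R}^d$, $d\geq1$, be a bounded domain. We deal with the Cauchy problem
\begin{equation}\label{K}
\left\{\begin{aligned}
&\pa_{tt}u-\Big(1+\int_\Omega|\nabla u|^2dx\Big)\Delta u=0,\qquad u|_{\pa\Omega}=0,\\
&u(0)=u_0,\quad \pa_tu(0)=u_1,
\end{aligned}\right.
\end{equation}
which for $d=1$ is Kirchhoff's model of an elastic string. Let $\{e_a\}_{a\geq1}$ be a real orthonormal basis of Dirichlet eigenfunctions, with $-\Delta e_a=\lambda_a^2e_a$ and $\lambda_a>0$. Put
$$H^s:=\Big\{u=\sum_a u_ae_a\;\Big|\;u_a\in\mb{R},\ \|u\|_s^2:=\sum_a\lambda_a^{2s}u_a^2<\infty\Big\}.$$
For data in $H^{3/2}\times H^{1/2}$, the problem \eqref{K} has a unique local solution in that space \cite{AP96}. We call it the strong solution. The energy
$$\tfrac12\|\pa_tu\|_0^2+\tfrac12\|u\|_1^2+\tfrac14\|u\|_1^4$$
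only controls the space $H^1\times H^0$. By a \emph{global finite energy solution} we mean a function
$$u\in C([0,\infty);H^1)\cap C^1([0,\infty);H^0)\cap C^2([0,\infty);H^{-1})$$
which takes the initial data and satisfies the equation in $H^{-1}$ at every time.

For many nonlinear wave equations, the energy bound gives global weak solutions by compactness. This argument fails for \eqref{K}, because the nonlinearity $\|u\|_1^2$ is not weakly continuous. Hence two basic questions have remained open. Do general Sobolev data have global solutions, at least in the energy space? Are solutions unique in the energy space? See \cite{L78,GG23} for the background. We give a positive answer to the first question outside a linear subspace of data, and a negative answer to the second.

To describe the subspace, split the energy of the datum into frequency bands of unit length, and count the bands above a given level:
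\begin{equation}\label{bands}
\mu_n:=\sum_{n\leq\lambda_a<n+1}\big(\lambda_a^2u_{0,a}^2+u_{1,a}^2\big),\qquad
\mc{N}(G):=\#\{n\geq0\mid\mu_n\geq e^{-G}\}.
\end{equation}
We call the datum \emph{thin} if $\mc{N}(G)=O(G^{13})$ as $G\to\infty$. In other words, the decreasing rearrangement of $\{\mu_n\}$ is $O(e^{-cn^{1/13}})$ for some $c>0$.

\begin{theorem}\label{th1}
Let $s>1$ and $0<\alpha<\min\{1,2s-2\}$. Assume that $(u_0,u_1)\in H^s\times H^{s-1}$ is not thin. Then for every sufficiently large $K$, the problem \eqref{K} has a global finite energy solution such that
\begin{equation}\label{at0}
\lim_{t\to0^+}t^{-\alpha}\big(\|u(t)\|_1^2-\|u_0\|_1^2\big)=K,
\end{equation}
\begin{equation}\label{atinf}
\sup_{t\geq0}\,(1+t)^{-\alpha}\|u(t)\|_1<\infty,\qquad\lim_{t\to\infty}\|u(t)\|_1=\infty.
\end{equation}
In particular, there is a continuum of global finite energy solutions. Moreover, if $s\geq\frac32$ and the strong solution exists on $[0,T_0]$, then a continuum of global finite energy solutions coincide with it on $[0,T_0]$.
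\end{theorem}

The theorem requires no smallness of the datum and no condition on the spectrum of $\Omega$. Thin data form a linear subspace, because the counting function of a sum of two data is at most $\mc{N}_1(G+2)+\mc{N}_2(G+2)$. So on any line through a datum which is not thin, the theorem applies to all points but at most one. A sufficient condition for not being thin is that $\sum_n\mu_n^p=\infty$ for some $p>0$.

Next we turn to random data. Let $\mathsf{g}_a,\mathsf{g}'_a$ be independent standard Gaussian variables, and set
\begin{equation}\label{gauss}
u_0=\sum_a\varrho_a\lambda_a^{-1}\mathsf{g}_ae_a,\qquad u_1=\sum_a\varrho_a\mathsf{g}'_ae_a.
\end{equation}

\begin{theorem}\label{th2}
Assume that $\sum_a\lambda_a^{2s-2}\varrho_a^2<\infty$ for some $s>1$, and that $\varrho_a\geq ce^{-\lambda_a^\theta}$ for some $c>0$ and $0<\theta<\frac1{13}$. Then the conclusions of Theorem \ref{th1} hold almost surely for the datum \eqref{gauss}.
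\end{theorem}

This covers power law variances of every Sobolev regularity above the energy space, and also some Gevrey classes.

The limits of these results should be stated clearly. We say nothing about thin data or about the endpoint $s=1$. Some restriction is needed for non-uniqueness, since data with finitely many modes have only one solution. Our solutions gain energy, at a polynomial rate of $\|u\|_1$ as slow as we wish. The theorems therefore decide neither whether strong solutions are global, nor whether energy conserving solutions exist globally or are unique.

We now review earlier work. Global existence for analytic data is due to Bernstein \cite{B40} and Poho\v{z}aev \cite{P75}, and Nishihara \cite{N84} treated quasi-analytic data. Global solutions are also known for data whose spectrum has very large gaps, see Manfrin \cite{M05}. Ghisi and Gobbino \cite{GG23} extended this to the energy space. Theirs is the closest earlier result, and Theorem \ref{th1} treats the opposite situation, where many frequencies are present. For the integrable Kirchhoff--Poho\v{z}aev equation, Campos, Killip and Visan \cite{CKV26} recently built global solutions for all data in the energy space, and left their uniqueness open. That result concerns a special nonlinearity, different from the one in \eqref{K}. Blow-up examples for Kirchhoff equations with an external force are given in \cite{GG26}.

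For small Sobolev data, normal form methods give long but finite times. Baldi and Haus \cite{BH20,BH22} reached the time $\varepsilon^{-4}$ on tori for all data of size $\varepsilon$, and $\varepsilon^{-6}$ under a non-resonance condition. On an interval, Liu and Xiang \cite{LX25} reached $\varepsilon^{-r}$ for most sufficiently regular data. Their equation has no external parameter, and they let the amplitudes of the solution take its place. This principle goes back to \cite{KP96,BFG20}. In \cite{LX25} it is carried out on a non-Hamiltonian vector field, obtained from the diagonalization of \cite{BH20} and a change of time. That vector field has the form
\begin{equation}\label{vf}
\pa_\tau z_a=-\ii\lambda_az_a+F\bar z_a,
\end{equation}
where the real scalar $F$ is the same for all modes.

From \cite{LX25} we take the form \eqref{vf}. Our construction also resembles theirs in the use of amplitudes in place of an external parameter. There the amplitudes serve to avoid resonances. Here they have to reproduce a prescribed function of time, and the rational fractions of that paper are not needed. The main points are the following.

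\textbf{(i) An external parameter to be removed.} If an external function of time is added to the tension $1+\|u\|_1^2$, then the total tension can be prescribed, and the problem becomes linear. We replace a part of this function with the energy of very high modes. These modes are driven by a much smaller external term of high frequency, which we call the pump. The pump is removed in the same way at later steps. This type of iteration is familiar from the work of Shnirelman \cite{S97} and of De Lellis and Sz\'ekelyhidi \cite{DS09} on the Euler equations, and Theorem \ref{th1} is analogous to Wiedemann's theorem \cite{W11}.

\textbf{(ii) Exciting the amplitudes.} In contrast with fluids, oscillations cannot simply be added to a solution. Each mode obeys the linear equation \eqref{vf}, so a mode which vanishes initially vanishes forever. We must use the tail of the given datum. We amplify it by parametric resonance, a mechanism used for linear equations by Colombini, De Giorgi and Spagnolo \cite{CDS79}.

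\textbf{(iii) Moving the amplitudes up and down.} Resonance produces increasing energy profiles, whereas the function to be reproduced oscillates. Therefore, after the amplification, we detune the pump. In a normal form given by a Bogoliubov transformation, the actions are almost constant, while the energy follows the strength of the pump in both directions. The detuned pump resonates with other modes, so it can only act during a fixed fraction of the amplification time. This is why we let the tension grow like a power.

\textbf{(iv) Frequency modulation and measure estimate.} The contribution of one excited band to the tension may oscillate as much as its mean. In the normal form, a pump of amplitude $\rho$ and detuning $\ell$ shifts the frequency by about $-\rho^2/(2\ell)$. This is the counterpart of the correction $\frac a{16}\sum_dI_d^2/(d^2-a^2)$ in \cite{LX25}. We use the shift to give independent random phases to many bands. A measure estimate in the manner of Salem and Zygmund \cite{SZ54} then shows that the oscillations cancel uniformly in time.

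The paper is arranged as follows. Section \ref{sec2} introduces the transformed system and a normal form lemma. Section \ref{sec3} studies one band under one pump. In Section \ref{sec4} we combine many bands and prove Theorem \ref{th41}, which is the step of the iteration. Sections \ref{sec5} and \ref{sec6} contain the proofs of Theorems \ref{th1} and \ref{th2}.

\section{The transformed system and normal form}\label{sec2}
In this section we rewrite \eqref{K} as a linear system together with one scalar constraint. Then we show how to eliminate non-resonant terms. Until the end of Section \ref{sec5}, the datum is fixed and satisfies the assumptions of Theorem \ref{th1}. We write $y_0=\|u_0\|_1^2$, and $\|\cdot\|$ is the norm of $\ell^2$.

\subsection{Prescribed tension}
The tension will be $e^{4g}$, where $g$ is a function of a new time $\tau$.

\begin{definition}
A function $g:[0,\infty)\to\mb{R}$ is \emph{admissible} if it is absolutely continuous on bounded intervals, $e^{4g(0)}=1+y_0$, and $g'$ has bounded variation on compact subintervals of $(0,\infty)$.
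\end{definition}

For admissible $g$, let $z[g]=\{z_a\}$ be the solution of
\begin{equation}\label{lin}
\pa_\tau z_a=-\ii\lambda_az_a+g'\bar z_a,\qquad z_a(0)=e^{g(0)}\lambda_au_{0,a}+\ii e^{-g(0)}u_{1,a}.
\end{equation}
For $\tau'\leq\tau''$ one has
\begin{equation}\label{gron}
e^{-\int_{\tau'}^{\tau''}|g'|}\,|z_a(\tau')|\leq|z_a(\tau'')|\leq e^{\int_{\tau'}^{\tau''}|g'|}\,|z_a(\tau')|,
\end{equation}
and hence $z[g]\in C([0,\infty);\ell^2)$. The real variables $X_a=e^{-g}\re z_a$ and $V_a=e^g\im z_a$ satisfy
\begin{equation}\label{XV}
\pa_\tau X_a=\lambda_ae^{-2g}V_a,\qquad\pa_\tau V_a=-\lambda_ae^{2g}X_a,
\end{equation}
with $X_a(0)=\lambda_au_{0,a}$ and $V_a(0)=u_{1,a}$. Define
\begin{equation}\label{defect}
Y[g]:=\|\re z[g]\|^2,\qquad\mc{D}[g]:=e^{6g}-e^{2g}-Y[g].
\end{equation}
In the time $t=\int_0^\tau e^{-2g}$, the function $u=\sum_a\lambda_a^{-1}X_ae_a$ satisfies $\pa_tu=\sum_aV_ae_a$ and
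$$\pa_{tt}u=e^{4g}\Delta u=\big(1+\|u\|_1^2+e^{-2g}\mc{D}[g]\big)\Delta u.$$
Thus $\mc{D}[g]$ is the external parameter which we must remove.

\begin{lemma}\label{limit}
Let $g_n$ be admissible. Assume that $g_n\to g$ in $\mb{R}$ and $z[g_n]\to z$ in $\ell^2$, uniformly on bounded intervals. Assume also that $\mc{D}[g_n]\to0$ pointwise and $\int_0^\infty e^{-2g}=\infty$. Then \eqref{K} has a global finite energy solution such that $1+\|u(t)\|_1^2=e^{4g(\tau)}$, where $t=\int_0^\tau e^{-2g}$.
\end{lemma}

\begin{proof}
The system \eqref{XV} contains no derivative of $g$, so we can pass to the limit in its integral form. Hence $X=e^{-g}\re z$ and $V=e^g\im z$ solve \eqref{XV} and are continuous in $\ell^2$. Since $\mc{D}[g_n]\to0$, one has $e^{4g}=1+\|X\|^2$. The map $\tau\mapsto t$ is a $C^1$ diffeomorphism of $[0,\infty)$. The functions $u_a=X_a/\lambda_a$ satisfy $\pa_tu_a=V_a$ and $\pa_tV_a=-(1+\|u\|_1^2)\lambda_a^2u_a$. The right sides are continuous in $H^0$ and $H^{-1}$ respectively, which gives the conclusion.
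\end{proof}

\subsection{Elimination of non-resonant terms}
Propagators are regarded as real linear maps of $\mb{C}$.

\begin{lemma}\label{nf}
Let $Q,N\in L^1([\tau_*,T];\mb{C})$. Assume that the propagator of $v'=Q\bar v$ satisfies
$$\|U(\tau,\tau')\|\leq Be^{\phi(\tau)-\phi(\tau')},\qquad\tau_*\leq\tau'\leq\tau\leq T,$$
where $B\geq1$, and $\phi$ is continuous with $\phi(\tau_*)=0$. Put
$$\chi(\tau)=\int_{\tau_*}^\tau N,\qquad\varepsilon=\sup|\chi|\,\Big(1+\int_{\tau_*}^T\big(|Q|+|N|\big)\Big).$$
If $B\varepsilon\leq\frac18$, then every solution of $v'=(Q+N)\bar v$ satisfies
$$|v(\tau)-U(\tau,\tau_*)v(\tau_*)|\leq12B^2\varepsilon\,e^{\phi(\tau)}|v(\tau_*)|.$$
\end{lemma}

\begin{proof}
Set $\tilde v=v-\chi\bar v$. Then $|v|\leq2|\tilde v|$ and
$$\tilde v'=Q\bar{\tilde v}+\big(Q\bar\chi-\chi\bar Q-\chi\bar N\big)v.$$
The coefficient of $v$ has $L^1$ norm at most $2\varepsilon$. By Duhamel's formula, $W:=\sup e^{-\phi}|\tilde v|$ satisfies $W\leq B|v(\tau_*)|+4B\varepsilon W$, so that $W\leq2B|v(\tau_*)|$. The same formula gives $|\tilde v-U(\tau,\tau_*)v(\tau_*)|\leq4B\varepsilon We^\phi$. Finally, $|v-\tilde v|\leq2\varepsilon We^\phi$.
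\end{proof}

To estimate $\chi$ we integrate by parts. If $f$ has bounded variation on an interval $I$, then
\begin{equation}\label{ibp}
\Big|\int_If(\tau)e^{2\ii\xi\tau}d\tau\Big|\leq\frac{\sup_I|f|+\Var_If}{|\xi|},\qquad\xi\neq0.
\end{equation}

\section{Amplitude and frequency modulation}\label{sec3}
In this section we study a mode at distance $\delta\in\mb{R}$ from the frequency of a single pump. From now on,
$$q:=\tfrac98.$$
Fix $0<\tau_*<T$ and $C_*>0$. The constants of this section depend only on these three numbers. Let $\tau_0\in[2\tau_*,T/q]$, $\kappa\geq2$ and $\varsigma\in\{\pm1\}$. Let $r\in C_c^\infty((\tau_0,q\tau_0))$ be real, with
\begin{equation}\label{rcond}
|\tanh2r|\leq\tfrac12,\qquad\|r\|_{C^2}\leq C_*.
\end{equation}
We consider on $[\tau_*,T]$ the equation
\begin{equation}\label{model}
w'=-\ii\delta w+A\bar w,\qquad
A(\tau)=\begin{cases}
0,&\tau<\tau_0/2,\\
\varsigma\kappa,&\tau_0/2\leq\tau<\tau_0,\\
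\rho(\tau)e^{8\ii\kappa\tau},&\tau\geq\tau_0,
\end{cases}
\end{equation}
where $\rho=4\kappa\tanh2r$. Note that
\begin{equation}\label{Abound}
\sup|A|\leq2\kappa,\qquad\Var A\leq C\kappa^2.
\end{equation}

\subsection{The resonant stage}
Put $\gamma=\sqrt{(\kappa^2-\delta^2)_+}$.

\begin{lemma}\label{res}
The following holds on $[\tau_0/2,\tau_0]$.
\begin{enumerate}
\item[(i)] The propagator over a time $t$ has norm at most $\min\{e^{\kappa t},C\kappa e^{\gamma t}\}$. Its norm is at most $3$ if $|\delta|\geq2\kappa$.
\item[(ii)] If $|\delta|<\kappa$, then $|w|^2$ is convex.
\item[(iii)] If $|\delta|\leq1$ and $w_0=w(\tau_0/2)$, then
$$w(\tau_0)=\tfrac12e^{\kappa\tau_0/2}\big(w_0+\varsigma\bar w_0+O(\kappa^{-1})|w_0|\big).$$
\end{enumerate}
\end{lemma}

\begin{proof}
The bound $e^{\kappa t}$ is Gronwall's inequality. The map $\mc{B}w=-\ii\delta w+\varsigma\kappa\bar w$ satisfies $\mc{B}^2=\kappa^2-\delta^2$ and $\|\mc{B}\|\leq\kappa+|\delta|$. Thus
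$$e^{t\mc{B}}=\cosh\gamma t+\frac{\sinh\gamma t}{\gamma}\mc{B}\quad\text{if }|\delta|\leq\kappa,\qquad
e^{t\mc{B}}=\cos\tilde\gamma t+\frac{\sin\tilde\gamma t}{\tilde\gamma}\mc{B}\quad\text{if }|\delta|\geq\kappa,$$
where $\tilde\gamma=\sqrt{\delta^2-\kappa^2}$, and both quotients equal $t$ when $|\delta|=\kappa$. The quotients are bounded by $te^{\gamma t}$ and by $\min\{t,1/\tilde\gamma\}$ respectively. This proves (i).

For $|\delta|<\kappa$ one has $e^{t\mc{B}}w_0=e^{\gamma t}w_++e^{-\gamma t}w_-$, where $w_\pm=\frac12(1\pm\mc{B}/\gamma)w_0$. The square of its modulus is $e^{2\gamma t}|w_+|^2+e^{-2\gamma t}|w_-|^2$ plus a constant, which gives (ii). If $|\delta|\leq1$, then $\gamma=\kappa+O(\kappa^{-1})$ and $\mc{B}w_0/\gamma=\varsigma\bar w_0+O(\kappa^{-1})|w_0|$, which gives (iii).
\end{proof}

\subsection{The non-resonant stage}
After the time $\tau_0$, the detuning is $\ell:=\delta+4\kappa$.

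\begin{lemma}\label{nonres}
If $|\ell|\geq3\kappa$, then the propagator between any two times in $[\tau_0,T]$ has norm at most $C$. If $|\delta|\leq\kappa^{3/4}$ and $\kappa$ is large, then for $\tau\in[\tau_0,T]$ one has
\begin{equation}\label{dress}
w(\tau)=e^{4\ii\kappa\tau}\big(\cosh r\;\xi-\ii\sinh r\;\bar\xi\big)+O(\kappa^{-1/4})|w(\tau_0)|,
\end{equation}
where
\begin{equation}\label{freq}
\xi(\tau)=\exp\Big(-4\ii\kappa\tau_0-\ii\int_{\tau_0}^\tau\omega\Big)w(\tau_0),\qquad\omega=\sqrt{\ell^2-\rho^2}.
\end{equation}
\end{lemma}

\begin{proof}
The function $\zeta=e^{-4\ii\kappa\tau}w$ solves $\zeta'=-\ii\ell\zeta+\rho\bar\zeta$. Since $|\rho/\ell|\leq\frac23$, we can define $r_\delta$ and $\omega$ by
$$\tanh2r_\delta=\frac\rho\ell=\frac{4\kappa}\ell\tanh2r,\qquad\omega=\frac\ell{\cosh2r_\delta}.$$
For $\ell>0$ this agrees with \eqref{freq}. One has $\|r_\delta\|_{C^2}\leq C$, $r_\delta(\tau_0)=0$, and
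$$\ell\cosh r_\delta-\rho\sinh r_\delta=\omega\cosh r_\delta,\qquad\rho\cosh r_\delta-\ell\sinh r_\delta=\omega\sinh r_\delta.$$
The real linear map $J\psi=-\ii\bar\psi$ satisfies $J^2=1$. Set
$$\zeta=e^{r_\delta J}\psi=\cosh r_\delta\;\psi-\ii\sinh r_\delta\;\bar\psi.$$
By the two identities above, the equation becomes
$$\psi'=-\ii\omega\psi+\ii r_\delta'\bar\psi.$$
Hence $|\psi|$ changes at most by the factor $e^{\int|r_\delta'|}$, and the first assertion follows.

Now $v=e^{\ii\int_{\tau_0}^\tau\omega}\psi$ solves $v'=N\bar v$ with $N=\ii r_\delta'e^{2\ii\int_{\tau_0}^\tau\omega}$. Since $\|r_\delta'/\omega\|_{C^1}\leq C/\kappa$, an integration by parts shows that $\int_{\tau_0}^\tau N=O(\kappa^{-1})$. Lemma \ref{nf} on $[\tau_0,T]$, with $Q=0$, gives $\psi=\xi+O(\kappa^{-1})|w(\tau_0)|$. If $|\delta|\leq\kappa^{3/4}$, then $r_\delta=r+O(\kappa^{-1/4})$, and \eqref{dress} follows.
\end{proof}

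We combine the two stages. Let $\phi_\delta$ be the continuous function which vanishes at $\tau_*$ and has the following slopes. The slope is $\gamma$ on $[\tau_0/2,\tau_0]$. It is $2\kappa$ on $[\tau_0,q\tau_0]$ if $-7\kappa<\delta<-\kappa$. It is zero in all other cases. By Lemmas \ref{res} and \ref{nonres}, and by Gronwall's inequality when $|\ell|<3\kappa$, the propagator of \eqref{model} satisfies
\begin{equation}\label{prop}
\|U_\delta(\tau,\tau')\|\leq C\kappa\,e^{\phi_\delta(\tau)-\phi_\delta(\tau')},\qquad\tau'\leq\tau.
\end{equation}
The two nonzero slopes never occur for the same $\delta$. They give $2\phi_\delta(T)=\gamma\tau_0$ and $2\phi_\delta(T)=\kappa\tau_0/2$ respectively. Therefore
\begin{equation}\label{phi}
\begin{aligned}
&2\phi_\delta\leq\kappa\tau_0&&\text{for all }\delta,\\
&2\phi_\delta\leq\kappa\tau_0-\tau_*\sqrt\kappa&&\text{for }|\delta|>\kappa^{3/4},\\
&\phi_\delta=0\ \text{ and }\ \|U_\delta\|\leq C&&\text{for }|\delta|\geq7\kappa.
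\end{aligned}
\end{equation}

\section{From external to internal parameters}\label{sec4}
In this section we show that a small change of $g$ can add a prescribed function to $Y[g]$. For a function $H$ on $[0,\infty)$, write
$$H^\sharp(\tau):=H(\tau)-H(\tau/q).$$

\begin{theorem}\label{th41}
Let $g$ be admissible, and let $\beta:(0,\infty)\to[0,\frac18]$ be continuous. Let $0<2\tau_*<\tau^*$. Let $H$ be continuous and nondecreasing, equal to $0$ on $[0,2\tau_*]$ and to a constant $h>0$ on $[\tau^*,\infty)$. Then for any $T\geq q\tau^*$ and $\eta>0$, there is an admissible $\tilde g$ such that
\begin{enumerate}
\item[(i)] $\tilde g'-g'$ is supported in $[\tau_*,q\tau^*]$, and $|\tilde g-g|\leq\eta$ on $[0,\infty)$;
\item[(ii)] $\big|Y[\tilde g]-Y[g]-H-\beta H^\sharp\big|\leq\eta$ on $(0,T]$;
\item[(iii)] $\|z[\tilde g]-z[g]\|\leq2\sqrt H+\eta$ on $[0,T]$.
\end{enumerate}
\end{theorem}

We first fix some auxiliary objects. For $0<\sigma<\frac1{20}$, let $\varpi$ be the largest increment of $H$ on an interval of length $2\sigma\tau^*$. Choose $\sigma$ so small that
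\begin{equation}\label{sigma}
8\varpi+\sigma h\leq\frac\eta4,\qquad2\sqrt\varpi\leq\frac\eta2.
\end{equation}
Choose a smooth real function $r_*$ on $[\tau_*,T]$ with
\begin{equation}\label{rstar}
|\tanh2r_*|\leq\tfrac12,\qquad|\cosh2r_*-1-\beta|\leq\sigma.
\end{equation}
This is possible, because $\cosh x\leq\frac98$ implies $|\tanh x|\leq\frac{\sqrt{17}}9<\frac12$. Choose $\chi_1\in C_c^\infty((1+\frac\sigma2,q))$, with values in $[0,1]$ and equal to $1$ on $[1+\sigma,q-\sigma]$. Choose a real function $\chi_2\in C_c^\infty((1,1+\frac\sigma2))$ with $8\int\chi_2^2=\frac\pi2$.

The construction depends on a large integer $G$, and we put
$$M=G^2,\qquad S=G^{10}.$$
Below, $C$ may depend on everything fixed so far, but not on $G$. The symbol $o(1)$ refers to $G\to\infty$. It is uniform in $\tau\in[\tau_*,T]$, in all indices, and in the random choices made later. We write $z=z[g]$.

\subsection{Choice of the bands}
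Let $\nu_n=\sum_{n\leq\lambda_a<n+1}|z_a(\tau_*)|^2$. By \eqref{lin} and \eqref{gron}, one has $C^{-1}\mu_n\leq\nu_n\leq C\mu_n$.

\begin{lemma}\label{centers}
For arbitrarily large $G$, there are integers $\Lambda_1,\dots,\Lambda_M$ such that, with $m_j:=\nu_{\Lambda_j}$,
\begin{equation}\label{sep}
2S\leq\Lambda_j\leq e^{CG},\qquad|\Lambda_i-\Lambda_j|>2S\quad\text{for }i\neq j,
\end{equation}
\begin{equation}\label{mass}
C^{-1}e^{-G}\leq m_j\leq\frac C{GM},\qquad\nu_n\leq2m_j\quad\text{for }|n-\Lambda_j|\leq G^2.
\end{equation}
\end{lemma}

\begin{proof}
The datum is not thin, so $\mc{N}(G)\geq4G^{13}$ for arbitrarily large integers $G$. List the indices counted by $\mc{N}(G)$ in increasing order. Keep those of rank $3Sk+1$, for $k=1,\dots,G^3$. They are at least $3S$, and their mutual distances are at least $3S$.

Starting from each of them, repeat the following move as long as possible: replace $n$ by some $n'$ with $|n'-n|\leq G^2$ and $\nu_{n'}>2\nu_n$. The value of $\nu_n$ starts above $C^{-1}e^{-G}$ and stays below $C$. So there are at most $2G$ moves, and the total displacement is at most $2G^3<S/2$.

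The final indices satisfy the separation and the lower bound in \eqref{sep}, and the first and last inequalities in \eqref{mass}. They are at most $e^{CG}$, because $\nu_n\leq Cn^{2-2s}$. Keep the $M$ indices with the smallest values of $\nu_n$. Each of these values is at most $\|z(\tau_*)\|^2/(G^3-G^2)$.
\end{proof}

Define the disjoint sets of modes
$$W_j=\{a\mid|\lambda_a-\Lambda_j|\leq S\},$$
and put $\delta_a=\lambda_a-\Lambda_j$ for $a\in W_j$. All these modes have $\lambda_a\geq S$. Hence, by \eqref{gron},
\begin{equation}\label{tail}
\sum_j\sum_{a\in W_j}|z_a(\tau)|^2=o(1).
\end{equation}
By \eqref{mass} one also has
\begin{equation}\label{near}
\sum_{a\in W_j,\ |\delta_a|\leq7\kappa}|z_a(\tau_*)|^2\leq C\kappa m_j\qquad\text{for }2\leq\kappa\leq G/\tau_*.
\end{equation}

\subsection{Construction of the pump}
Let $\tau_j\in(2\tau_*,\tau^*]$ be the first time at which $H=jh/M$. Then
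\begin{equation}\label{count}
0\leq H(x)-\frac hM\#\{j\mid\tau_j\leq x\}\leq\frac hM\qquad\text{for all }x\geq0.
\end{equation}
For $a\in W_j$, let $w_a$ solve \eqref{model} with $\delta=\delta_a$, $\tau_0=\tau_j$ and $w_a(\tau_*)=e^{\ii\Lambda_j\tau_*}z_a(\tau_*)$. The remaining parameters $\varsigma_j,\kappa_j,r_j$ of \eqref{model} are chosen in three steps.

\textbf{Step 1: The sign.} The values $w_a(\tau_j/2)$ do not depend on these parameters, and $|w_a(\tau_j/2)|=|z_a(\tau_*)|$. Since $|w+\bar w|^2+|w-\bar w|^2=4|w|^2$, we can choose $\varsigma_j$ so that
$$\sum_{a\in W_j,\ 0\leq\delta_a<1}|w_a+\varsigma_j\bar w_a|^2(\tau_j/2)\geq2m_j.$$

\textbf{Step 2: The strength.} Fix a continuous function $\chi_0$ with values in $[0,1]$, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. The quantity
$$E_j(\kappa)=\sum_{a\in W_j}\chi_0(\delta_a/\kappa)\,|w_a(\tau_j)|^2$$
is continuous in $\kappa$ and does not depend on $r_j$. By Lemma \ref{res} (i), (iii) and \eqref{near}, there is a constant $\kappa_0$ such that
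\begin{equation}\label{Ej}
\tfrac14m_je^{\kappa\tau_j}\leq E_j(\kappa)\leq C\kappa m_je^{\kappa\tau_j}\qquad\text{for }\kappa_0\leq\kappa\leq G/\tau_*.
\end{equation}
For large $G$, it follows from \eqref{mass} that $E_j(\kappa_0)<2h/M<E_j(G/\tau_*)$. Choose $\kappa_j$ in between with $E_j(\kappa_j)=2h/M$. By \eqref{mass} and \eqref{Ej} one has $\kappa_je^{\kappa_j\tau^*}\geq G/C$. Thus
\begin{equation}\label{kappa}
\min_j\kappa_j\to\infty,\qquad\kappa_j\leq CG,\qquad m_je^{\kappa_j\tau_j}\leq\frac{8h}M.
\end{equation}

\textbf{Step 3: The modulation.} Let $\mathsf{s}_j\in\{\pm1\}$ and $\mathsf{t}_j\in\{0,1\}$, for $1\leq j\leq M$, be independent and uniformly distributed. Put
\begin{equation}\label{rj}
r_j(\tau)=\mathsf{s}_j\,r_*(\tau)\chi_1(\tau/\tau_j)+\mathsf{t}_j\,(\kappa_j\tau_j)^{-1/2}\chi_2(\tau/\tau_j).
\end{equation}
The two terms have disjoint supports. So for large $G$ the conditions \eqref{rcond} hold, with $C_*$ independent of $G$.

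Let $A_j$ be the resulting coefficient in \eqref{model}. Define the pump $P$ and the new function $\tilde g$ by
\begin{equation}\label{pump}
P(\tau)=2\re\sum_{j=1}^MA_j(\tau)e^{-2\ii\Lambda_j\tau},\qquad\tilde g(\tau)=g(\tau)+\int_0^\tau P.
\end{equation}
Then $\tilde g$ is admissible, and $P$ is supported in $[\tau_*,q\tau^*]$. By \eqref{Abound} and \eqref{kappa},
\begin{equation}\label{Pbound}
\int|P|\leq CG^3,\qquad\sum_j\big(\sup|A_j|+\Var A_j\big)\leq CG^4.
\end{equation}

Let $Z_j(\tau)\in\ell^2$ have the components $e^{-\ii\Lambda_j\tau}w_a(\tau)$ for $a\in W_j$ with $|\delta_a|\leq\kappa_j^{3/4}$, and zero otherwise. Put $Z=\sum_jZ_j$. The next lemma says that $Z$ is the only visible effect of the pump.

\begin{lemma}\label{main}
For large $G$ and $\tau\in[\tau_*,T]$, one has
\begin{equation}\label{Zj}
\|Z_j(\tau_j)\|^2=\frac{2h+o(1)}M,\qquad\|Z_j(\tau)\|^2\leq\frac{4h}M,
\end{equation}
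\begin{equation}\label{early}
\|Z_j(\tau)\|^2=\frac{o(1)}M\qquad\text{if }\tau\leq(1-\sigma)\tau_j,
\end{equation}
\begin{equation}\label{approx}
\|z[\tilde g](\tau)-z(\tau)-Z(\tau)\|=o(1).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{prop}, \eqref{phi}, \eqref{near} and \eqref{kappa},
\begin{equation}\label{middle}
\sum_{\substack{a\in W_j\\\kappa_j^{3/4}<|\delta_a|<7\kappa_j}}|w_a(\tau)|^2\leq C\kappa_j^3m_je^{\kappa_j\tau_j-\tau_*\sqrt{\kappa_j}}=\frac{o(1)}M.
\end{equation}
Together with $E_j(\kappa_j)=2h/M$, this gives the first part of \eqref{Zj}. For $\tau\leq(1-\sigma)\tau_j$, Lemma \ref{res} (i) and \eqref{near} give
$$\|Z_j(\tau)\|^2\leq C\kappa_jm_je^{(1-2\sigma)\kappa_j\tau_j},$$
and \eqref{early} follows from \eqref{kappa}. On $[\tau_j/2,\tau_j]$ the function $\|Z_j\|^2$ is convex, so it is bounded by its values at the endpoints. For $\tau\geq\tau_j$ we use \eqref{dress} and $e^{2|r_j|}\leq\sqrt3$. They give $\|Z_j(\tau)\|^2\leq(\sqrt3+o(1))\|Z_j(\tau_j)\|^2$. This completes the proof of \eqref{Zj}.

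To prove \eqref{approx}, write $\tilde z=z[\tilde g]$, and note that $\tilde z(\tau_*)=z(\tau_*)$. The function $v=e^{\ii\lambda_a\tau}\tilde z_a$ solves
$$v'=(g'+P)e^{2\ii\lambda_a\tau}\bar v.$$
We apply Lemma \ref{nf} in two ways.

\textbf{Case 1:} $a$ belongs to no $W_j$. Take $Q=g'e^{2\ii\lambda_a\tau}$ and $N=Pe^{2\ii\lambda_a\tau}$, with $B=C$ and $\phi=0$. Since $|\lambda_a\pm\Lambda_j|\geq S$ for all $j$, the estimates \eqref{ibp} and \eqref{Pbound} give $\varepsilon\leq CG^7/S=CG^{-3}$. Therefore
$$|\tilde z_a(\tau)-z_a(\tau)|\leq CG^{-3}|z_a(\tau_*)|.$$

\textbf{Case 2:} $a\in W_j$. Take $Q=A_je^{2\ii\delta_a\tau}$, and let $N$ be the sum of the other terms. The equation $v'=Q\bar v$ is \eqref{model} for $w=e^{-\ii\delta_a\tau}v$. So by \eqref{prop} we may take $B=CG$ and $\phi=\phi_{\delta_a}$. The terms of $N$ contain the factors $e^{2\ii\xi\tau}$, where $\xi$ is $\lambda_a$, or $\lambda_a+\Lambda_i$, or $\lambda_a-\Lambda_i$ with $i\neq j$. In each case $|\xi|\geq S$. As $g'$ has bounded variation on $[\tau_*,T]$, we again get $\varepsilon\leq CG^{-3}$. Therefore
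$$|\tilde z_a(\tau)-e^{-\ii\Lambda_j\tau}w_a(\tau)|\leq CG^{-1}e^{\phi_{\delta_a}(\tau)}|z_a(\tau_*)|.$$
By \eqref{phi}, \eqref{near} and \eqref{kappa}, the sum of the squares of these errors, over all $j$ and all $a\in W_j$, is at most
$$CG^{-2}\Big(\sum_j\kappa_jm_je^{\kappa_j\tau_j}+\|z(\tau_*)\|^2\Big)\leq CG^{-1}.$$

It remains to discard the components $w_a$ which do not appear in $Z$, and the components $z_a$ with $a\in\bigcup_jW_j$. The $w_a$ with $\kappa_j^{3/4}<|\delta_a|<7\kappa_j$ have total norm $o(1)$ by \eqref{middle}. Those with $|\delta_a|\geq7\kappa_j$ have total norm $o(1)$ by \eqref{phi} and \eqref{tail}. The $z_a$ are handled by \eqref{tail}.
\end{proof}

\subsection{Measure estimate}
Put $Y_j=\|\re Z_j\|^2$. This function depends only on the random pair $(\mathsf{s}_j,\mathsf{t}_j)$, so the $Y_j$ are independent.

\begin{lemma}\label{measure}
With probability tending to $1$ as $G\to\infty$, one has
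$$\sup_{[\tau_*,T]}\Big|\sum_jY_j-H-\beta H^\sharp\Big|\leq\frac{3\eta}4.$$
\end{lemma}

\begin{proof}
We first compute the mean. Let $a\in W_j$ with $|\delta_a|\leq\kappa_j^{3/4}$, and apply Lemma \ref{nonres}. On the support of the second term of \eqref{rj}, one has $r_j=O(\kappa_j^{-1/2})$. There the frequency is shifted by
$$\ell-\omega=\frac{\rho^2}{\ell+\omega}=8\kappa_jr_j^2\,(1+o(1)).$$
The integral of this shift is $8\mathsf{t}_j\int\chi_2^2+o(1)=\frac\pi2\mathsf{t}_j+o(1)$. Elsewhere $\omega$ is not random, because it is even in $r_j$. Hence for $\tau\geq(1+\sigma)\tau_j$, the formula \eqref{dress} gives
$$\re\big(e^{-\ii\Lambda_j\tau}w_a\big)=\re\big(b\,\ii^{\mathsf{t}_j}\xi_a\big)+o(1)|w_a(\tau_j)|.$$
Here $\xi_a$ is not random, $|\xi_a|=|w_a(\tau_j)|$, and
$$b=e^{\ii\vartheta}\cosh r_j+\ii e^{-\ii\vartheta}\sinh r_j,\qquad\vartheta=(4\kappa_j-\Lambda_j)\tau,\qquad r_j=\mathsf{s}_jr_*\chi_1(\tau/\tau_j).$$
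The average of $(\re(b\,\ii^{\mathsf{t}_j}\xi_a))^2$ over $\mathsf{t}_j$ is $\frac12|b|^2|\xi_a|^2$. Moreover $|b|^2=\cosh2r_j+\sinh2r_j\sin2\vartheta$, and the last term has zero average over $\mathsf{s}_j$. Summing over $a$ and using \eqref{Zj}, we obtain
\begin{equation}\label{mean}
\mb{E}Y_j(\tau)=\frac hM\Big(\cosh\big(2r_*(\tau)\chi_1(\tau/\tau_j)\big)+o(1)\Big)\qquad\text{for }\tau\geq(1+\sigma)\tau_j.
\end{equation}

Fix $\tau$, and compare $\mb{E}Y_j(\tau)$ with
$$\frac hM\big(\mathbf{1}_{\tau_j\leq\tau}+\beta(\tau)\mathbf{1}_{\tau/q<\tau_j\leq\tau}\big).$$
By \eqref{count}, the sum of these numbers over $j$ is $H+\beta H^\sharp+o(1)$. Suppose that $\tau/\tau_j$ is not in $(1-\sigma,1+\sigma)\cup(q-\sigma,q)$. Then the difference is at most $\frac hM(\sigma+o(1))$, by \eqref{rstar}, \eqref{early} and \eqref{mean}. For every other $j$ the difference is at most $4h/M$, and $\tau_j$ lies within $\sigma\tau^*$ of $\tau$ or of $\tau/q$. By \eqref{count}, there are at most $2M\varpi/h+2$ such indices. Thus \eqref{sigma} gives
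\begin{equation}\label{meansum}
\Big|\sum_j\mb{E}Y_j-H-\beta H^\sharp\Big|\leq8\varpi+\sigma h+o(1)\leq\frac\eta4+o(1).
\end{equation}

Hoeffding's inequality \cite{H63} states that for $M$ independent variables with values in $[0,c]$, the sum deviates from its mean by at least $x$ with probability at most $2e^{-2x^2/(Mc^2)}$. With $c=4h/M$, we get for each $\tau$
$$\mb{P}\Big(\Big|\sum_j(Y_j-\mb{E}Y_j)(\tau)\Big|\geq\frac\eta4\Big)\leq2\exp\Big(-\frac{\eta^2G^2}{128h^2}\Big).$$
By \eqref{model}, \eqref{sep} and \eqref{Zj}, the function $\sum_j(Y_j-\mb{E}Y_j)$ has Lipschitz constant at most $e^{CG}$. So its supremum is determined up to $\eta/8$ by its values on a fixed grid of $e^{CG}$ points, with a larger $C$. The union bound over the grid tends to zero. Together with \eqref{meansum}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th41}]
Take $G$ large as in Lemma \ref{centers}, and fix values of $\mathsf{s}_j,\mathsf{t}_j$ for which the estimate of Lemma \ref{measure} holds. By \eqref{ibp}, \eqref{sep} and \eqref{Pbound}, one has $|\tilde g-g|\leq CG^4/S$. This gives (i).

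On $[0,\tau_*]$ one has $\tilde g=g$ and $H=0$, so (ii) and (iii) are trivial there. On $[\tau_*,T]$, the vector $Z$ is bounded and supported in $\bigcup_jW_j$. By \eqref{tail} and \eqref{approx},
$$Y[\tilde g]=Y[g]+\sum_jY_j+o(1),$$
and (ii) follows. Finally, \eqref{count}, \eqref{Zj} and \eqref{early} give
$$\|Z(\tau)\|^2\leq4H(\tau+\sigma\tau^*)+o(1)\leq4H(\tau)+4\varpi+o(1).$$
Hence (iii) follows from \eqref{sigma} and \eqref{approx}.
\end{proof}

\section{Proof of Theorem \ref{th1}}\label{sec5}
We first choose a tension whose external parameter has the form $H+\beta H^\sharp$. Then we remove this parameter by infinitely many applications of Theorem \ref{th41}.

\subsection{The initial step}
For $L>0$, define the increasing admissible function $g_0\geq0$ by
\begin{equation}\label{g0}
e^{4g_0(\tau)}=1+y_0+L\tau^\alpha.
\end{equation}
Put
$$c_\alpha=1-q^{-\alpha},\qquad\beta_*=\frac{c_\alpha}{24},\qquad H(\tau)=\frac{Le^{2g_0(\tau)}\tau^\alpha}{1+c_\alpha/16}.$$
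The function $H$ is continuous and strictly increasing, with $H(0)=0$ and
\begin{equation}\label{sharp}
c_\alpha H\leq H^\sharp\leq H.
\end{equation}

\begin{lemma}\label{start}
For all sufficiently large $L$, one has $\mc{D}[g_0]=H+\beta_0H^\sharp$ on $(0,\infty)$, where $\beta_0$ is continuous and $\beta_*\leq\beta_0\leq\frac1{12}$.
\end{lemma}

\begin{proof}
Since $g_0'\geq0$, the quantity $e^{-2g_0}|z_a|^2$ is nonincreasing by \eqref{gron}. Let $I_a$ be its initial value, which does not depend on $L$. Then $X_a^2\leq I_a$, and \eqref{XV} gives
$$|\pa_\tau X_a^2|=2\lambda_ae^{-2g_0}|\re z_a\,\im z_a|\leq\lambda_aI_a.$$
Therefore
$$\big|\|X(\tau)\|^2-y_0\big|\leq\sum_aI_a\min\{1,\lambda_a\tau\}\leq C_1\tau^\alpha,\qquad C_1:=\sum_a\lambda_a^\alpha I_a.$$
The constant $C_1$ is finite because $\alpha<2s-2$. It follows that
$$\mc{D}[g_0]=e^{2g_0}\big(L\tau^\alpha+y_0-\|X\|^2\big)=\Big(1+\frac{c_\alpha}{16}\Big)(1+\epsilon)H,\qquad|\epsilon(\tau)|\leq\frac{C_1}L.$$
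For $L\geq96C_1/c_\alpha$ we get $\frac{c_\alpha}{24}H\leq\mc{D}[g_0]-H\leq\frac{c_\alpha}{12}H$. The conclusion follows from \eqref{sharp}.
\end{proof}

Fix such an $L$. We now split $H$ into the pieces to be removed at the successive steps. Choose $1>x_0>x_1>\cdots>0$ with $H(x_n)\leq4^{-n}$. Let $p_n=4^{-n}$ on $[x_n,n+1]$ and $p_n=1$ elsewhere. Put
$$R_n(\tau)=\int_0^\tau p_n\,dH,\qquad H_n=R_n-R_{n+1}.$$
Then $R_0=H$, and
\begin{equation}\label{Rn}
R_n^\sharp\geq4^{-n}c_\alpha H\ \text{ on }[0,\infty),\qquad R_n\leq4^{-n}(1+H)\ \text{ on }[0,n+1].
\end{equation}
Since $p_{n+1}\leq p_n$, the function $H_n$ is continuous and nondecreasing. It vanishes on $[0,x_{n+1}]$ and equals a positive constant on $[n+2,\infty)$.

\subsection{The iteration}
\begin{lemma}[Iterative Lemma]\label{iter}
Assume that $g_n$ is admissible, with $|g_n-g_0|\leq1-2^{-n}$, and with $g_n'=g_0'$ on $(q(n+1),\infty)$. Assume that on $(0,\infty)$
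\begin{equation}\label{ind}
\mc{D}[g_n]=R_n+\beta_nR_n^\sharp,\qquad|\beta_n-\beta_0|\leq(1-2^{-n})\beta_*,
\end{equation}
where $\beta_n$ is continuous. Then there are $g_{n+1}$ and $\beta_{n+1}$ which satisfy the same assumptions with $n+1$ in place of $n$. Moreover,
\begin{align}
\label{dg}|g_{n+1}-g_n|&\leq2^{-n-1}\min\{1,\tau\}&&\text{on }[0,\infty),\\
\label{dz}\|z[g_{n+1}]-z[g_n]\|&\leq2^{2-n}\sqrt{1+H}&&\text{on }[0,n+1].
\end{align}
\end{lemma}

\begin{proof}
By Lemma \ref{start} and \eqref{ind}, one has $0\leq\beta_n\leq\frac1{12}+\frac1{24}=\frac18$. Apply Theorem \ref{th41} to $g_n$, $\beta_n$ and $H_n$, with $\tau_*=x_{n+1}/2$ and $\tau^*=n+2$. The parameters $T\geq q\tau^*$ and $\eta\leq2^{-n-1}\tau_*$ will be chosen below. Call the resulting function $g_{n+1}$.

Since $g_{n+1}=g_n$ on $[0,\tau_*]$, part (i) of that theorem gives \eqref{dg}. It also gives $g_{n+1}'=g_0'$ on $(q(n+2),\infty)$. Part (iii) and \eqref{Rn} give \eqref{dz}.

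By \eqref{defect} and \eqref{ind},
$$\mc{D}[g_{n+1}]=R_{n+1}+\beta_nR_{n+1}^\sharp+\mc{E}_1-\mc{E}_2,$$
where
\begin{align*}
\mc{E}_1&=\big(e^{6g_{n+1}}-e^{2g_{n+1}}\big)-\big(e^{6g_n}-e^{2g_n}\big),\\
\mc{E}_2&=Y[g_{n+1}]-Y[g_n]-H_n-\beta_nH_n^\sharp.
\end{align*}
We claim that $T$ and $\eta$ can be chosen so that
\begin{equation}\label{claim}
|\mc{E}_1|+|\mc{E}_2|\leq8^{-n-1}\beta_*c_\alpha H\qquad\text{on }(0,\infty).
\end{equation}
Both errors vanish on $(0,\tau_*]$. In the rest of the proof, $C_n$ denotes constants independent of $T$ and $\eta$.

For $\tau\geq\tau_*$ one has $1\leq e^{6g_0}\leq C_nH$ by \eqref{g0}. Hence $|\mc{E}_1|\leq C_n\eta H$ on $[\tau_*,\infty)$. By Theorem \ref{th41} (ii), also $|\mc{E}_2|\leq C_n\eta H$ on $[\tau_*,T]$.

By Theorem \ref{th41} (iii), both $z[g_n]$ and $z[g_{n+1}]$ have norm at most $C_n$ at the time $q\tau^*$. After that time $g_n'=g_{n+1}'=g_0'\geq0$, so by \eqref{gron} both norms are at most $C_ne^{g_0}$. As $H_n$ is bounded, we obtain
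$$|\mc{E}_2|\leq C_ne^{2g_0}\leq C_nT^{-\alpha}H\qquad\text{on }[T,\infty).$$
Taking $T$ large and $\eta$ small gives \eqref{claim}.

Set $\beta_{n+1}=\beta_n+(\mc{E}_1-\mc{E}_2)/R_{n+1}^\sharp$. This function is continuous on $(0,\infty)$. By \eqref{Rn} and \eqref{claim}, one has $|\beta_{n+1}-\beta_n|\leq2^{-n-1}\beta_*$. Thus \eqref{ind} holds for $n+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
By Lemma \ref{start}, the assumptions of Lemma \ref{iter} hold for $n=0$. We obtain a sequence $\{g_n\}$. By \eqref{dg}, it converges uniformly to a function $g$ with
\begin{equation}\label{close}
|g-g_0|\leq\min\{1,\tau\}.
\end{equation}
By \eqref{dz}, the sequence $z[g_n]$ converges in $\ell^2$, uniformly on bounded intervals. By \eqref{Rn} and \eqref{ind}, one has $0\leq\mc{D}[g_n]\leq2R_n\to0$. By \eqref{g0} and \eqref{close}, the time $t=\int_0^\tau e^{-2g}$ satisfies
\begin{equation}\label{time}
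1+t\geq c(1+\tau)^{1-\alpha/2}\geq c(1+\tau)^{1/2}
\end{equation}
for some $c>0$. Hence Lemma \ref{limit} gives a global finite energy solution with $1+\|u(t)\|_1^2=e^{4g(\tau)}$.

The right side is comparable to $(1+\tau)^\alpha$, so \eqref{time} implies \eqref{atinf}. As $t\to0^+$, one has $\tau/t\to\sqrt{1+y_0}$, and \eqref{close} gives $\|u(t)\|_1^2=y_0+L\tau^\alpha+O(\tau)$. Thus \eqref{at0} holds with $K=L(1+y_0)^{\alpha/2}$, which is an arbitrary large number.

Finally, let $s\geq\frac32$, and let $u$ be the strong solution on $[0,T_0]$. Then $\pa_t\|u\|_1^2=2\sum_a\lambda_a^2u_a\pa_tu_a$ is continuous, so the tension is of class $C^1$. By \eqref{gron}, the band energies \eqref{bands} at the times $0$ and $T_0$ are comparable, uniformly in $n$. Hence the datum $(u(T_0),\pa_tu(T_0))\in H^{3/2}\times H^{1/2}$ is not thin. We continue $u$ after $T_0$ by any of the solutions just constructed for this datum. The equation also holds at $T_0$, because its nonlinear term is continuous in $H^{-1}$.
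\end{proof}

\section{The case of Gaussian data}\label{sec6}
We first check that on every domain a positive proportion of the unit bands contain a frequency.

\begin{lemma}\label{gaps}
There is a constant $C_\Omega$ such that for every $\lambda\geq1$, some $a$ satisfies $|\lambda_a-\lambda|\leq C_\Omega$.
\end{lemma}

\begin{proof}
Fix $\varphi\in C_c^\infty(\Omega)$ with $\|\varphi\|_{L^2}=1$. The function $f=\varphi e^{\ii\lambda x_1}$ has norm $1$, and $\|(\Delta+\lambda^2)f\|_{L^2}\leq C_\Omega\lambda$. Expanding $f$ in the basis $\{e_a\}$, we find an index $a$ with $|\lambda_a^2-\lambda^2|\leq C_\Omega\lambda$. It remains to divide by $\lambda_a+\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
One has $\mb{E}(\|u_0\|_s^2+\|u_1\|_{s-1}^2)=2\sum_a\lambda_a^{2s-2}\varrho_a^2<\infty$. So the datum belongs almost surely to $H^s\times H^{s-1}$.

For each $n\geq1$ such that $[n,n+1)$ contains a frequency, choose one of them and denote it by $\lambda_{a_n}$. By the Borel--Cantelli lemma, almost surely $|\mathsf{g}_{a_n}|\geq n^{-2}$ for all but finitely many such $n$. For these $n$, when they are large,
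$$\mu_n\geq\varrho_{a_n}^2\mathsf{g}_{a_n}^2\geq e^{-3n^\theta}.$$
By Lemma \ref{gaps}, it follows that $\mc{N}(G)\geq c'G^{1/\theta}$ for some $c'>0$ and all large $G$. Since $1/\theta>13$, the datum is almost surely not thin, and Theorem \ref{th1} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AP96} A. Arosio and S. Panizzi, On the well-posedness of the Kirchhoff string, \emph{Trans. Amer. Math. Soc.} 348 (1996).

\bibitem{BH20} P. Baldi and E. Haus, On the existence time for the Kirchhoff equation with periodic boundary conditions, \emph{Nonlinearity} 33 (2020).

\bibitem{BH22} P. Baldi and E. Haus, Longer lifespan for many solutions of the Kirchhoff equation, \emph{SIAM J. Math. Anal.} 54 (2022).

\bibitem{BFG20} J. Bernier, E. Faou and B. Gr\'ebert, Rational normal forms and stability of small solutions to nonlinear Schr\"odinger equations, \emph{Ann. PDE} 6 (2020).

\bibitem{B40} S. Bernstein, Sur une classe d'\'equations fonctionnelles aux d\'eriv\'ees partielles, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 4 (1940).

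\bibitem{CKV26} L. Campos, R. Killip and M. Visan, Existence and equicontinuity of solutions to the Kirchhoff--Pohozaev wave equation, arXiv:2608.25047.

\bibitem{CDS79} F. Colombini, E. De Giorgi and S. Spagnolo, Sur les \'equations hyperboliques avec des coefficients qui ne d\'ependent que du temps, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} (4) 6 (1979).

\bibitem{DS09} C. De Lellis and L. Sz\'ekelyhidi Jr., The Euler equations as a differential inclusion, \emph{Ann. of Math.} 170 (2009).

\bibitem{GG23} M. Ghisi and M. Gobbino, Global solutions to the Kirchhoff equation with spectral gap data in the energy space, \emph{NoDEA Nonlinear Differential Equations Appl.} 30 (2023).

\bibitem{GG26} M. Ghisi and M. Gobbino, Billiards, refraction, and blow-up for Kirchhoff equations, arXiv:2609.14502.

\bibitem{H63} W. Hoeffding, Probability inequalities for sums of bounded random variables, \emph{J. Amer. Statist. Assoc.} 58 (1963).

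\bibitem{KP96} S. Kuksin and J. P\"oschel, Invariant Cantor manifolds of quasi-periodic oscillations for a nonlinear Schr\"odinger equation, \emph{Ann. of Math.} 143 (1996).

\bibitem{L78} J.-L. Lions, On some questions in boundary value problems of mathematical physics, in \emph{Contemporary Developments in Continuum Mechanics and Partial Differential Equations}, North-Holland, 1978.

\bibitem{LX25} J. Liu and D. Xiang, Almost global solutions of Kirchhoff equation, arXiv preprint, May 2025.

\bibitem{M05} R. Manfrin, On the global solvability of Kirchhoff equation for non-analytic initial data, \emph{J. Differential Equations} 211 (2005).

\bibitem{N84} K. Nishihara, On a global solution of some quasilinear hyperbolic equation, \emph{Tokyo J. Math.} 7 (1984).

\bibitem{P75} S. I. Poho\v{z}aev, On a class of quasilinear hyperbolic equations, \emph{Mat. Sb.} 96 (1975).

\bibitem{SZ54} R. Salem and A. Zygmund, Some properties of trigonometric series whose terms have random signs, \emph{Acta Math.} 91 (1954).

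\bibitem{S97} A. Shnirelman, On the nonuniqueness of weak solution of the Euler equation, \emph{Comm. Pure Appl. Math.} 50 (1997).

\bibitem{W11} E. Wiedemann, Existence of weak solutions for the incompressible Euler equations, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 28 (2011).

\end{thebibliography}
\end{document}
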